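\documentclass{amsart}

\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
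\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sub}{Sub}

\title{Lifting subgroup schemes and isogenies to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field of characteristic $p$, every finite commutative group scheme and every abelian variety lifts to characteristic zero. We determine the range in which the same holds for subgroups and isogenies. All $m$-step filtrations of finite commutative group schemes with Lie algebra of dimension at most $r$ lift if and only if $(m-1)(r-1)\leq 2$. In particular, short exact sequences lift when $r\leq 3$, and need not lift when $r=4$. Isogenies of abelian varieties lift in dimension at most $3$, and over large fields they need not lift in dimension $4$. The moduli spaces of principally polarized abelian varieties of dimension $g$ with a finite subgroup scheme are all flat if and only if $g\leq 4$.
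\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of lifting exact sequences of finite commutative group schemes, and isogenies of $p$-divisible groups and abelian varieties, from characteristic $p$ to characteristic zero. In each case we find a sharp numerical threshold: below it everything lifts, and above it the moduli space has components which lie entirely in characteristic $p$.

For the objects themselves, the lifting problem has long been settled. Oort and Mumford proved in 1968 that finite commutative group schemes lift \cite{OM68}, and Mumford, Norman and Oort did the same for polarized abelian varieties \cite{Mum69,NO80}. Stronger results are available for special classes of groups. Grothendieck showed that the stack of $n$-truncated Barsotti--Tate groups is smooth over $\Z$ \cite{Ill85}, and Kothari and Mundinger showed that its Frobenius analogue, the stack of $n$-smooth groups, is smooth over $\Fp$ \cite{KM24}. Madapusi and Mondal recently proved smoothness for stacks of extensions of $n$-truncated Barsotti--Tate groups \cite{MM25}. Morphisms are known to behave worse than objects. An endomorphism of $\alpha_p$ need not lift, and there are similar obstructions for abelian varieties with prescribed endomorphisms \cite{Oor92,vDdB21}.

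We consider diagrams in which no endomorphism is prescribed, namely filtrations and chains of isogenies. Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$.

\begin{definition}\label{definition: lift}
An \emph{$m$-step filtered group scheme} $G_\bullet$ is a commutative finite locally free group scheme $G$ together with finite locally free closed subgroups
\[ 0=G_0\subseteq G_1\subseteq\cdots\subseteq G_m=G. \]
A filtered group scheme or a chain of isogenies over $k$ \emph{lifts to characteristic zero} if its base change to some algebraically closed extension $k'$ is the special fiber of an object of the same kind over a complete discrete valuation ring of characteristic zero with residue field $k'$.
\end{definition}

All the terms of the filtration or chain are allowed to deform. For a finite commutative group scheme $G$ over $k$ with Cartier dual $G^\vee$, put
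\[ r(G)=\min(\dim\Lie G,\ \dim\Lie G^\vee). \]

\begin{theoremalpha}\label{thm:finite}
Let $m,r\geq 1$. The following are equivalent:
\begin{enumerate}[(a)]
\item $(m-1)(r-1)\leq 2$;
\item every chain of isogenies $X_0\to\cdots\to X_m$ of $p$-divisible groups over $k$ whose dimension or codimension is at most $r$ lifts to characteristic zero;
\item every $m$-step filtered group scheme $G_\bullet$ over $k$ with $r(G)\leq r$ lifts to characteristic zero.
\end{enumerate}
\end{theoremalpha}

Taking $m=2$, we find that an exact sequence $0\to G'\to G\to G''\to 0$ lifts whenever $r(G)\leq 3$. On the other hand, for every $p$ there is an exact sequence over a finite field with $r(G)=4$ which does not lift, although each of its three terms does. Thus the stack of short exact sequences of finite commutative group schemes is not flat over $\Z$.

\begin{remark}
For $m=1$, assertion (c) is the theorem of Oort and Mumford. The case $r=1$ belongs to the one-dimensional theory of Drinfeld and Katz--Mazur \cite{KaM85}. The new positive cases are $(m,r)=(2,2),(2,3),(3,2)$, and the theorem says that there are no others.
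\end{remark}

\begin{remark}
The obstruction is invisible for groups killed by $p$. A filtration of such a group comes from a periodic chain of $p$-divisible groups, and these lift by G\"ortz's flatness theorem for local models \cite{Gor01}. It is already visible for $n$-smooth groups: if $E$ is a supersingular elliptic curve, then a general composition series of $(E\times E)[F^5]$ refining the Frobenius filtration does not lift (Example \ref{example: composition series}).
\end{remark}

For abelian varieties one asks for lifts which are abelian schemes, and not merely formal ones. This requirement costs exactly as much as one more arrow in the chain.

\begin{theoremalpha}\label{thm:abelian}
Let $m\geq 1$ and $0\leq s\leq g$. Consider chains of isogenies $A_0\to\cdots\to A_m$ of abelian varieties over $k$ of dimension $g$ and $p$-rank $g-s$.
\begin{enumerate}[(a)]
\item If $m(s-1)\leq 2$, then every such chain lifts to characteristic zero, together with any given polarization of $A_0$.
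\item If $m(s-1)\geq 3$, then there are such a chain and a polarization of $A_0$ which cannot be lifted together. If moreover $k$ has transcendence degree greater than $s(s+1)/2$ over $\Fp$, then there is such a chain which does not lift at all.
\end{enumerate}
\end{theoremalpha}

In particular, when $k$ is uncountable, all isogenies of $g$-dimensional abelian varieties over $k$ lift if and only if $g\leq 3$. The threshold moves by one for principal polarizations. Let $\cA_{g,1}$ be the moduli scheme over $\Z_{(p)}$ of principally polarized abelian schemes of dimension $g$ with a full level structure of some fixed level at least $3$ and prime to $p$. Let $\cA_{g,1}[N\text{-Isog}]$ parametrize in addition a finite locally free subgroup of order $N$.

\begin{theoremalpha}\label{thm:principal}
The schemes $\cA_{g,1}[N\text{\rm -Isog}]$ are flat over $\Z_{(p)}$ for all $N$ if and only if $g\leq 4$. For $g\geq 5$, there is a principally polarized abelian variety of dimension $g$ over $k$ with a finite subgroup scheme such that the pair does not lift to characteristic zero.
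\end{theoremalpha}

For $g=1$ this is the flatness of the moduli problem $[N\text{-Isog}]$ of Katz and Mazur \cite[Theorem 6.8.1]{KaM85}. No isotropy condition is imposed on the subgroup.

\begin{remark}\label{remark: open}
One case is left open. Over $\Fpbar$, we do not know whether every isogeny of abelian varieties lifts when the polarization may be chosen freely. The counterexamples in Theorems \ref{thm:finite} and \ref{thm:principal}, and the polarized ones in Theorem \ref{thm:abelian}, do exist over $\Fpbar$.
\end{remark}

We now describe the proofs. In characteristic zero, a $p$-divisible group has finitely many subgroups of each order. In characteristic $p$, the subgroups of $X$ move in families of a dimension $i(X)$ computed by Viehmann \cite{Vie08}. Each further isogeny in a chain therefore adds up to $i(X)$ parameters on the special fiber of the moduli space, and none on the generic fiber. The Newton stratum of $X$ has codimension $i(X)+\delta(X)$, where $\delta(X)$ is the defect. The lifting problem is thus governed by the sign of $(m-1)i(X)-\delta(X)$. We prove that $2i(X)\leq (r-1)\delta(X)$, and equality holds for the supersingular group of dimension $r$ (Lemma \ref{lemma: inequality}). This inequality is the source of the threshold in Theorem \ref{thm:finite}.

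Below the threshold, the deformation ring is cut out by as many equations as its codimension, and flatness follows. This way of proving a lifting theorem goes back to \cite{Mum69,NO80}. Above the threshold, we construct a family with more moduli than the closure of the generic fiber can contain. For finite group schemes one has to account for automorphisms, and we arrange for the filtered group to remember every term of the chain from which it comes. Families of isogenies were first used to obstruct liftings by Oort, in the setting of complex multiplication \cite{Oor92}. Spaces of single isogenies with group-theoretic structure are studied in \cite{XZ17,LM}.

The article is organized as follows. Section \ref{section: preliminaries} collects the dimension formulas and the deformation theory that we need. In Section \ref{section: existence} we construct lifts of chains of $p$-divisible groups and of filtered group schemes. Section \ref{section: obstruction} constructs the counterexamples and completes the proof of Theorem \ref{thm:finite}. Theorems \ref{thm:abelian} and \ref{thm:principal} are proved in Section \ref{section: abelian}.

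\section{Preliminaries}\label{section: preliminaries}

\subsection{Notation and conventions}

Group schemes are commutative. We write $W=W(k)$, with Frobenius $\sigma$, and we use contravariant Dieudonn\'e modules. The codimension of a $p$-divisible group is the dimension of its dual. For a finite locally free group scheme $G$, we write $\Sub(G)$ for the projective scheme of its finite locally free subgroups.

All the lifts that we construct are defined over finite extensions of $W$. Conversely, a finitely presented object which lifts over some integral domain of characteristic zero also lifts in the sense of Definition \ref{definition: lift}: one descends to a noetherian local domain and dominates it by a complete discrete valuation ring. Our counterexamples therefore do not lift over any such domain.

If $Y$ is a scheme of finite type over $\Z_{(p)}$, then $Y^{\fl}$ denotes the closure of $Y_\Q$ in $Y$. We have
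\begin{equation}\label{eq: flat closure}
\dim Y^{\fl}_{\Fp}\leq\dim Y_\Q,
\end{equation}
and every point of $Y$ with values in a domain of characteristic zero has its image in $Y^{\fl}$.

\subsection{Isogenies and Newton strata}

Let $X$ be a $p$-divisible group over an algebraically closed field of characteristic $p$. It is isogenous to a product of simple groups. Let $(d_j,c_j)$ be the dimensions and codimensions of the factors, listed with multiplicity. Put
\[
i(X)=\sum_j\frac{(c_j-1)(d_j-1)}{2}+\sum_{j<l}\min(d_jc_l,\,d_lc_j),
\qquad
\delta(X)=\sum_j(c_j+d_j-1).
\]
\'Etale and multiplicative factors contribute nothing to either sum, so both numbers depend only on the local-local part of $X$. If this part is supersingular of dimension $r$, then $i(X)=r(r-1)/2$ and $\delta(X)=r$.

\begin{proposition}[Viehmann]\label{proposition: subgroups}
For all $a$ we have $\dim\Sub(X[p^a])\leq i(X)$, with equality for large $a$.
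\end{proposition}

\begin{proof}
By \cite[Theorem B]{Vie08}, the reduced Rapoport--Zink space of quasi-isogenies $\rho\colon X\to X'$ has dimension $i(X)$. The assignment $H\mapsto(X\to X/H)$ is a monomorphism from $\Sub(X[p^a])_{\mathrm{red}}$ to this space, which gives the inequality. On an affine open subset of dimension $i(X)$, some multiple $p^b\rho$ of the universal quasi-isogeny is an isogeny. Its kernel defines a monomorphism from this open subset to $\Sub(X[p^a])$ for all large $a$.
\end{proof}

\begin{proposition}[{\cite[Theorem 3.2]{Oor01}, \cite[Theorem 1.2]{Ham15}}]\label{proposition: Newton}
Let $X_0/k$ have dimension $d$ and codimension $c$, and let $\mathcal X$ be its universal deformation in characteristic $p$, over $\Spec k[[t_1,\dots,t_{cd}]]$. If $X$ is the geometric fiber of $\mathcal X$ at a point $\eta$, then the closure of $\eta$ has dimension at most $cd-i(X)-\delta(X)$.
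\end{proposition}

In \cite{Ham15} the dimension of the Newton stratum is written as $\langle\rho,\mu+\nu\rangle-\frac12\delta(X)$. This agrees with the number above, because $\langle 2\rho,\mu\rangle=cd$ and
\[ \langle 2\rho,\nu\rangle=\sum_{j<l}|d_jc_l-d_lc_j|=cd-2i(X)-\delta(X). \]

\begin{lemma}\label{lemma: inequality}
Suppose that the local-local part of $X$ has dimension $d'$ and codimension $c'$. Then $2i(X)\leq(d'-1)c'$. If $r\geq1$ and $\min(c',d')\leq r$, then
\[ 2i(X)\leq(r-1)\,\delta(X). \]
\end{lemma}

\begin{proof}
We may assume that $X$ is local-local and nonzero, so that all $c_j,d_j\geq1$. Bounding each minimum by the average, we get
\[
2i(X)\leq\sum_j c_j(d_j-1)+\sum_{j\neq l}c_jd_l=\sum_jc_j(d'-1)=(d'-1)c'.
\]
The numbers $i(X)$ and $\delta(X)$ are unchanged by duality, so for the second claim we may assume $d'\leq r$. It then suffices to note that $c'=\sum c_j\leq\delta(X)$.
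\end{proof}

The next lemma says that the parameters counted by $i(X)$ are true moduli.

\begin{lemma}\label{lemma: finiteness}
Let $X$ and $Y$ be $p$-divisible groups over an algebraically closed field of characteristic $p$, and let $a\geq 0$. There are only finitely many subgroups $H\subseteq X[p^a]$ with $X/H\cong Y$.
\end{lemma}

\begin{proof}
Such an $H$ is the kernel of the restriction to $X[p^a]$ of some $f\in\Hom(X,Y)$. This restriction depends only on $f$ modulo $p^a$, and $\Hom(X,Y)$ is a finitely generated $\Z_p$-module.
\end{proof}

We will also use that for every $h$ there is an $n\geq1$ such that a $p$-divisible group $X/k$ of height $h$ is determined up to isomorphism by $X[p^n]$ \cite[Corollary 1.7]{Oor04}.

\subsection{Deformations of chains}

A $p$-divisible group over $k$ of dimension $d$ and codimension $c$ has universal deformation ring $W[[t_1,\dots,t_{cd}]]$ \cite[Corollaire 4.8]{Ill85}. The following two lemmas are standard.

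\begin{lemma}\label{lemma: equations}
Let $X_0\to\cdots\to X_m$ be a chain of isogenies of $p$-divisible groups over $k$ of dimension $d$ and codimension $c$. Its universal deformation ring is the quotient of a power series ring over $W$ in $(m+1)cd$ variables by an ideal generated by $mcd$ elements.
\end{lemma}

\begin{proof}
Let $(Q,\fm)$ be the completed tensor product over $W$ of the deformation rings of the $X_j$. By \cite[Proposition 2.9]{RZ96}, the locus where $f\colon X_{j-1}\to X_j$ lifts is defined by an ideal $I\subseteq\fm$, and the lift is unique. It suffices to show that $I$ has $cd$ generators.

For large $N$, the Artin--Rees lemma identifies the kernel of $Q/(\fm I+\fm^N)\to Q/(I+\fm^N)$ with $I/\fm I$. This kernel has square zero. By Grothendieck--Messing theory \cite[Chapter V]{Mes72}, the obstruction to lifting $f$ along this surjection is its failure to respect the Hodge filtrations, which is a $c\times d$ matrix with entries in $I/\fm I$. Modulo these entries $f$ lifts, so they generate $I/\fm I$. We conclude by Nakayama's lemma.
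\end{proof}

\begin{lemma}\label{lemma: flatness}
Let $R=W[[x_1,\dots,x_u]]/(f_1,\dots,f_v)$ be nonzero, and suppose that $\dim R/p\leq u-v$. Then $R$ is a complete intersection which is flat over $W$, and there is a local homomorphism from $R$ to a discrete valuation ring which is finite and flat over $W$.
\end{lemma}

\begin{proof}
The elements $f_1,\dots,f_v,p$ are part of a system of parameters of a regular local ring, so they form a regular sequence. This gives the first assertion. Complete $p$ to a system of parameters $p,y_1,\dots,y_{u-v}$ of the Cohen--Macaulay ring $R$. Then $R/(y_1,\dots,y_{u-v})$ is finite and flat over $W$. Take the normalization of its quotient by a minimal prime.
\end{proof}

\section{Existence of Lifts}\label{section: existence}

In this section we prove the implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) of Theorem \ref{thm:finite}. The first comes from a bound on the special fiber of the deformation space. The second comes from embedding a finite group scheme in a $p$-divisible group of the smallest possible dimension.

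\subsection{Chains of $p$-divisible groups}

\begin{theorem}\label{theorem: chains}
Let $m,r\geq1$ satisfy $(m-1)(r-1)\leq2$. Let $X_0\to\cdots\to X_m$ be a chain of isogenies of $p$-divisible groups over $k$ of dimension $d$ and codimension $c$, with $\min(c,d)\leq r$. Then its universal deformation ring $R$ is a complete intersection which is flat over $W$, and the chain lifts to characteristic zero.
\end{theorem}

\begin{proof}
By Lemmas \ref{lemma: equations} and \ref{lemma: flatness}, it suffices to show that $\dim R/p\leq cd$.

Let $\mathcal X$ be the universal deformation of $X_0$ over $D=\Spec k[[t_1,\dots,t_{cd}]]$. Let $\cF\to D$ be the projective scheme of flags $H_1\subseteq\cdots\subseteq H_m$ of finite locally free subgroups of $\mathcal X$, where $H_j$ has the same order as $\ker(X_0\to X_j)$. A deformation of the chain is the same as a deformation of $X_0$ together with the flag of kernels. Hence $R/p$ is a completed local ring of $\cF$, and it suffices to show that $\dim\cF\leq cd$.

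Let $Z$ be an irreducible component of $\cF$, let $\eta\in D$ be the image of its generic point, and let $X$ be the geometric fiber of $\mathcal X$ at $\eta$. The geometric fiber of $\cF$ at $\eta$ is contained in $\Sub(X[p^a])^m$ for some $a$. By Propositions \ref{proposition: subgroups} and \ref{proposition: Newton},
\[
\dim Z\leq\dim\overline{\{\eta\}}+\dim Z_\eta\leq cd-i(X)-\delta(X)+m\,i(X).
\]
The group $X$ again has dimension $d$ and codimension $c$. So Lemma \ref{lemma: inequality} gives
\[ (m-1)\,i(X)\leq\tfrac12(m-1)(r-1)\,\delta(X)\leq\delta(X), \]
and $\dim Z\leq cd$.
\end{proof}

\subsection{Filtered group schemes}

The following embedding is obtained by lifting structure equations, as in Cartier theory and in \cite[\S4.3]{KM24}. One extra term is added to the equations to make the height finite.

\begin{lemma}\label{lemma: embedding}
Every finite group scheme $G/k$ of $p$-power order embeds in a $p$-divisible group of dimension $\dim\Lie G$.
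\end{lemma}

\begin{proof}
The \'etale factor of $G$ embeds in a power of $\Q_p/\Z_p$, so assume that $G$ is connected. Let $M$ be its Dieudonn\'e module, and choose $n\geq1$ with $F^nM=0$. Let $e_1,\dots,e_d\in M$ lift a basis of $M/FM$, so that $d=\dim\Lie G$. The elements $F^je_l$ with $j<n$ generate $M$ over $W$, so we can write
\[ Ve_i=\sum_{l=1}^d\sum_{j=0}^{n-1}a_{ilj}F^je_l,\qquad a_{ilj}\in W. \]
Let $L$ be the free $W$-module with basis $x_{i,j}$ for $1\leq i\leq d$ and $0\leq j\leq n$. Put
\[ y_i=x_{i,n}+\sum_{l=1}^d\sum_{j=0}^{n-1}a_{ilj}x_{l,j}. \]
The $y_i$ and the $x_{i,j}$ with $j<n$ form a second basis. Define a $\sigma$-linear operator $F$ on $L$ by $Fx_{i,j}=x_{i,j+1}$ for $j<n$ and $Fy_i=px_{i,0}$. Then $F$ is injective, $pL\subseteq FL$, and $\dim L/FL=d$. So $L$, with $V=pF^{-1}$, is the Dieudonn\'e module of a $p$-divisible group $X$ of dimension $d$. We have $Vx_{i,0}=y_i$ and $Vx_{i,j}=px_{i,j-1}$ for $j\geq1$.

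The $W$-linear surjection $L\to M$ given by $x_{i,j}\mapsto F^je_i$ sends $y_i$ to $Ve_i$. The formulas above show that it commutes with $F$ and $V$. It therefore defines a closed immersion $G\to X$.
\end{proof}

\begin{corollary}\label{corollary: b implies c}
In Theorem \ref{thm:finite}, {\rm(b)} implies {\rm(c)}.
\end{corollary}

\begin{proof}
Let $G_\bullet$ be an $m$-step filtered group scheme with $r(G)\leq r$. It is the product of its $p$-part and a filtered constant group, so we may assume that $G$ has $p$-power order. Cartier duality takes lifts of $G_\bullet$ to lifts of $G^\vee$ with its filtration by the $(G/G_j)^\vee$, and conversely. So we may also assume that $\dim\Lie G\leq r$.

By Lemma \ref{lemma: embedding}, $G$ embeds in a $p$-divisible group $X$ of dimension at most $r$. By (b), the chain $X\to X/G_1\to\cdots\to X/G_m$ has a lift $\tilde X_0\to\cdots\to\tilde X_m$. The kernels of the maps $\tilde X_0\to\tilde X_j$ form a lift of $G_\bullet$.
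\end{proof}

\section{Obstructions to Lifting}\label{section: obstruction}

We now prove the implication (c) $\Rightarrow$ (a) of Theorem \ref{thm:finite}. We first bound the liftable locus in an arbitrary family of filtered group schemes, and then construct a family which exceeds the bound.

\subsection{The dimension of the liftable locus}

Let $G_\bullet$ be a filtered group scheme over an irreducible $k$-variety $T$. For $t\in T(k)$, let $I_t$ be the $k$-scheme of finite type which parametrizes a point $t'$ of $T$ together with an isomorphism $G_{\bullet,t'}\cong G_{\bullet,t}$.

\begin{proposition}\label{proposition: liftable locus}
Suppose that $\dim I_t\leq e$ for all $t\in T(k)$. Then the points $t\in T(k)$ for which $G_{\bullet,t}$ lifts to characteristic zero lie in a closed subset of dimension at most $e$.
\end{proposition}

\begin{proof}
The claim is local on $T$, so assume that $\OO(G)$ is free of rank $N$ and fix a basis. Let $\cH$ be the $\Z_{(p)}$-scheme parametrizing filtered group schemes with the same orders as $G_\bullet$, together with a basis of the coordinate ring. It is of finite type, since it is closed in the product of an affine space of structure constants and finitely many Grassmannians. The group $\GL_N$ acts on $\cH$ by changing the basis.

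Over $\overline\Q$ every finite group scheme is constant, so $\GL_N(\overline\Q)$ has finitely many orbits on $\cH(\overline\Q)$. Hence $\dim\cH_\Q\leq N^2$. By \eqref{eq: flat closure}, $\dim\cH^{\fl}_k\leq N^2$.

Consider the classifying morphism $\alpha\colon T\times\GL_{N,k}\to\cH_k$. Its fiber through $(t,\gamma)$ is isomorphic to $I_t$. So the closed set $\alpha^{-1}(\cH^{\fl}_k)$ has dimension at most $N^2+e$. If $G_{\bullet,t}$ lifts, then any basis of its coordinate ring lifts as well, so this closed set contains $\{t\}\times\GL_{N,k}$. It therefore contains $T'\times\GL_{N,k}$, where $T'$ is the closure of the set of liftable points. Thus $\dim T'\leq e$.
\end{proof}

To apply the proposition, we use that a finite group scheme $G/k$ satisfies
\begin{equation}\label{eq: Aut}
\dim\underline{\Aut}(G)\leq\dim\Lie G\cdot\dim\Lie G^\vee.
\end{equation}
Indeed, the Lie algebra of $\underline{\Aut}(G)$ is $\Hom(G,\mathbb G_a)\otimes\Lie G=\Lie G^\vee\otimes\Lie G$; see \cite[\S3.2.2]{Dri24}.

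\begin{example}\label{example: composition series}
Let $E/k$ be a supersingular elliptic curve and let $G=(E\times E)[F^5]$. This is a $5$-smooth group scheme of rank $2$ in the sense of \cite{KM24}. Each of the five quotients $G[F^j]/G[F^{j-1}]$ is isomorphic to $\alpha_p^2$, so the composition series of $G$ which refine the Frobenius filtration form a family over $T=(\mathbb P^1)^5$. A $k$-point of $I_t$ is determined by the underlying automorphism of $G$. Both $G$ and $G^\vee$ embed in abelian surfaces, so $\dim I_t\leq4$ by \eqref{eq: Aut}. Hence a general member of the family does not lift to characteristic zero.
\end{example}

\subsection{A supersingular family}\label{subsection: family}

To reach the threshold of Theorem \ref{thm:finite}, we let all $m+1$ terms of a chain move independently in their isogeny class.

Fix $m,r\geq1$ and a supersingular elliptic curve $E$ over $\Fpbar$. Let $X=E^r[p^\infty]$. By Proposition \ref{proposition: subgroups}, there are an integer $a$ and an irreducible subvariety $S\subseteq\Sub(X[p^a])$ over $\Fpbar$ of dimension $r(r-1)/2$. Choose $n\geq1$ such that $p$-divisible groups of height $2r$ over $k$ are determined by their $p^n$-torsion, and put $b=a+n$. Let
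\[ T=S^{m+1},\qquad\dim T=\tfrac12(m+1)r(r-1). \]
For a point $t=(H_0,\dots,H_m)$ of $T$, let $N_j\subseteq X$ be the preimage of $H_j$ under multiplication by $p^{jb}$. Since $X[p^{jb}]\subseteq N_j\subseteq X[p^{jb+a}]$, the group $N_{j+1}$ contains the preimage of $N_j$ under $p^n$. Put
\[ X_j=X/N_j\cong X/H_j,\qquad G_j=N_j/N_0. \]
We obtain over $T$ a chain of isogenies $X_0\to\cdots\to X_m$ and an $m$-step filtered group scheme $G_\bullet$, with
\begin{equation}\label{eq: deep}
X_j[p^n]\subseteq G_{j+1}/G_j\subseteq X_j\qquad(0\leq j<m).
\end{equation}

\begin{lemma}\label{lemma: family}
For all $t\in T(k)$ we have $\dim\Lie G_t=\dim\Lie G_t^\vee=r$ and $\dim I_t\leq r^2$.
\end{lemma}

\begin{proof}
We omit $t$ from the notation. By \eqref{eq: deep},
\[ X_j[p^n]=(G_{j+1}/G_j)[p^n]\qquad(0\leq j<m), \]
and $G[p^n]=X_0[p^n]$. Applying the snake lemma to multiplication by $p^n$ on $0\to G\to X_0\to X_m\to0$, we find that
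\[ X_m[p^n]\cong G/p^nG, \]
or dually $G^\vee[p^n]\cong X_m^\vee[p^n]$. Therefore $\Lie G=\Lie X_0$ and $\Lie G^\vee\cong\Lie X_m^\vee$ both have dimension $r$.

The same formulas show that the isomorphism class of $G_\bullet$ determines that of $X_j[p^n]$ for all $0\leq j\leq m$. By the choice of $n$, it determines that of $X_j\cong X/H_j$. By Lemma \ref{lemma: finiteness}, the image of $I_t\to T_k$ is finite. The nonempty fibers of this map are torsors under a subgroup of $\underline{\Aut}(G)$, so they have dimension at most $r^2$ by \eqref{eq: Aut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Theorem \ref{theorem: chains} and Corollary \ref{corollary: b implies c} give (a) $\Rightarrow$ (b) $\Rightarrow$ (c). Suppose that (a) fails. For the family above,
\[ \dim T-r^2=\tfrac r2\bigl((m-1)(r-1)-2\bigr)>0. \]
By Lemma \ref{lemma: family} and Proposition \ref{proposition: liftable locus}, there is a dense open subset of $T_k$ at whose $k$-points $G_{\bullet,t}$ does not lift. Since $r(G_t)=r$, (c) fails.
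\end{proof}

\section{Isogenies of Abelian Varieties}\label{section: abelian}

Put $D_g=g(g+1)/2$. Let $\cA_{g,e}$ be the moduli scheme over $\Z_{(p)}$ of $g$-dimensional abelian schemes with a polarization of degree $e^2$ and a level structure as in the introduction. Let $\cF\to\cA_{g,e}$ be the projective scheme of flags $H_1\subseteq\cdots\subseteq H_m$ of finite locally free subgroups of prescribed orders. It classifies chains of isogenies $A_0\to\cdots\to A_m$ of prescribed degrees, with a polarization and a level structure on $A_0$. In characteristic zero the map $\cF\to\cA_{g,e}$ is finite. So by \eqref{eq: flat closure},
\begin{equation}\label{eq: abelian bound}
\dim\cF^{\fl}_{\Fp}\leq D_g.
\end{equation}
Theorems \ref{thm:abelian} and \ref{thm:principal} follow from comparing this bound with the dimension of $\cF_k$.

\subsection{Lifting polarized chains}

\begin{lemma}\label{lemma: abelian flatness}
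Let $x\in\cF(k)$, and suppose that $\cF_k$ has dimension at most $D_g$ at $x$. Then $\cF$ is flat over $\Z_{(p)}$ at the image of $x$, and $x$ lifts to a discrete valuation ring which is finite and flat over $W$.
\end{lemma}

\begin{proof}
By the Serre--Tate theorem and Lemma \ref{lemma: equations}, the deformation ring of the unpolarized chain has a presentation with $(m+1)g^2$ variables and $mg^2$ equations. Lifting the polarization of $A_0$ imposes $g(g-1)/2$ further equations \cite[Theorem 2.3.3]{Oor71}. In the resulting presentation of the completed local ring of $\cF_W$ at $x$, the number of variables exceeds the number of equations by $D_g$. Now apply Lemma \ref{lemma: flatness}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}(a)]
The locus in $\cA_{g,e,k}$ of $p$-rank at least $g-s$ is open. It is the union of the loci of $p$-rank $g-s'$ for $0\leq s'\leq s$, and the locus of $p$-rank $g-s'$ has dimension $D_g-s'$ \cite[Theorem 4.1]{NO80}.

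If $A$ has $p$-rank $g-s'$, then the local-local part of $A[p^\infty]$ has dimension and codimension $s'$. So Lemma \ref{lemma: inequality} gives $i(A[p^\infty])\leq s'(s'-1)/2$. Subgroups of order prime to $p$ do not move. By Proposition \ref{proposition: subgroups}, the part of $\cF_k$ over the locus of $p$-rank $g-s'$ therefore has dimension at most
\[ D_g-s'+\tfrac12ms'(s'-1)=D_g+\tfrac{s'}2\bigl(m(s'-1)-2\bigr)\leq D_g. \]
We conclude by Lemma \ref{lemma: abelian flatness}.
\end{proof}

\subsection{Chains which do not lift}

We first show that ordinary factors do not help.

\begin{lemma}\label{lemma: ordinary factor}
Let $A_\bullet$ be a chain of isogenies of supersingular abelian varieties over $k$, and let $B/k$ be an ordinary abelian variety. Every polarization of $A_0\times B$ is a product $\lambda\times\lambda_B$. If the chain $A_\bullet\times B$ lifts to characteristic zero together with $\lambda\times\lambda_B$, then $A_\bullet$ lifts together with $\lambda$.
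\end{lemma}

\begin{proof}
The first claim holds because there are no nonzero homomorphisms between supersingular and ordinary abelian varieties.

Let $\tilde C_\bullet$ be a polarized lift of $A_\bullet\times B$ over a complete discrete valuation ring $R$. For a $p$-divisible group $Y$ over $R$, let $Y^{\mathrm{ll}}$ be the quotient of its connected part by its maximal multiplicative subgroup. This construction is functorial, and it commutes with duality and with passage to the special fiber. Hence $\tilde C_\bullet[p^\infty]^{\mathrm{ll}}$ is a lift of the chain $A_\bullet[p^\infty]$, along which $\lambda$ lifts. The Serre--Tate theorem gives a formal lift of $(A_\bullet,\lambda)$. Its first term is polarized, hence algebraizable. The other terms are quotients of the first by finite flat subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}(b)]
An abelian scheme over a discrete valuation ring admits a polarization. So by Lemma \ref{lemma: ordinary factor}, applied over the residue field of a lift, it suffices to prove both assertions for $g=s$ using supersingular chains.

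Take the family of \S\ref{subsection: family} with $r=s$, and put $A_j=E^s/N_j$. This is a chain of isogenies of abelian schemes over $T$, and
\[ \dim T-D_s=\tfrac s2\bigl(m(s-1)-2\bigr)>0. \]
Multiplication by $p^a$ induces an isogeny $A_0\to E^s$. Pulling back the product polarization and a level structure, we obtain a morphism $T_k\to\cF_k$ for suitable $e$ and suitable orders. It has finite fibers by Lemma \ref{lemma: finiteness}. By \eqref{eq: abelian bound}, its image is not contained in $\cF^{\fl}_k$. This proves the first assertion.

Now suppose that $k$ has transcendence degree greater than $D_s$. Choose $t=(H_0,\dots,H_m)\in T(k)$ whose image in $T$ has residue field of transcendence degree $D_s+1$. Suppose that $A_{\bullet,t}$ lifts over a complete discrete valuation ring $R$ with algebraically closed residue field $k'\supseteq k$. After choosing a polarization and a level structure, the lift is an $R$-point of $\cF$ for some $e$. By \eqref{eq: abelian bound}, its special fiber is defined over an algebraically closed subfield $k_0\subseteq k'$ of transcendence degree at most $D_s$.

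Let $\tau\in\Aut(k'/k_0)$. Since $X$ and $S$ are defined over $\Fpbar\subseteq k_0$, we have isomorphisms over $k'$
\[ X/\tau(H_j)\cong\tau^*(X/H_j)\cong X/H_j. \]
By Lemma \ref{lemma: finiteness}, the orbit of $t$ under $\Aut(k'/k_0)$ is finite. As $k_0$ and $k'$ are algebraically closed, this forces $t\in T(k_0)$, contrary to the choice of $t$.
\end{proof}

\begin{remark}
The last argument excludes all degrees $e$ at once. For each $e$ the liftable points of $T$ lie in a proper closed subset, but countably many such subsets might cover $T(\Fpbar)$. This is why the case mentioned in Remark \ref{remark: open} remains open.
\end{remark}

\subsection{Principal polarizations}

Let $\mathcal N_s\subseteq\cA_{g,1,k}$ be the locus where the local-local part of the $p$-divisible group is supersingular of dimension $s$. By \cite[Theorem 4.1]{Oor01}, which extends the case $s=g$ due to Li and Oort \cite{LO98}, it is nonempty and of pure codimension $D_s-\lfloor s^2/4\rfloor$.

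\begin{proof}[Proof of Theorem \ref{thm:principal}]
The scheme $\cA_{g,1}[N\text{-Isog}]$ is $\cF$ with $e=m=1$.

Suppose that $g\leq4$. By Lemma \ref{lemma: abelian flatness} and Proposition \ref{proposition: subgroups}, it suffices to check that on each Newton stratum of $\cA_{g,1,k}$ the number $i(A[p^\infty])$ is at most the codimension. A stratum of $p$-rank $g-s$ has codimension at least $s$. If $s\leq3$, then $i(A[p^\infty])\leq s(s-1)/2\leq s$. If $s=4$, there are three Newton polygons:
\[
\begin{array}{l|c|c}
\text{simple factors }(d_j,c_j)&i(A[p^\infty])&\text{codimension}\\\hline
(1,3),(3,1)&1&\geq4\\
(1,2),(1,1),(2,1)&3&\geq4\\
(1,1),(1,1),(1,1),(1,1)&6&6
\end{array}
\]
The inequality holds in each case, so $\cF$ is flat.

Suppose that $g\geq5$. The stratum $\mathcal N_5$ has codimension $15-6=9$, and $i(A[p^\infty])=10$ on it. Apply Proposition \ref{proposition: subgroups} at a geometric generic point of $\mathcal N_5$. For a suitable power $N$ of $p$, it shows that
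\[ \dim\cF_k\geq D_g-9+10>D_g. \]
By \eqref{eq: abelian bound}, some $k$-point of $\cF$ lies outside $\cF^{\fl}$. The corresponding pair does not lift, and $\cF$ is not flat.
\end{proof}

\end{document}
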